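\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\op}{{\rm op}}
\newcommand{\pgp}{\phi^{\rm GP}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{Metastable Bose-Einstein Condensation in Dilute Gases with Bound States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The atoms used in condensation experiments attract each other and can bind
into molecules, so the observed condensate is not a ground state. We prove
that it is a long-lived state of the many-body Schr\"odinger equation. The
pair potential may have any number of bound states and a scattering length
of either sign, and it need not be stable. In the Gross-Pitaevskii limit,
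complete condensation persists, the condensate obeys the Gross-Pitaevskii
equation, and Bogoliubov's wave function is accurate in norm. A trapped
condensate at a nondegenerate local minimum of the energy functional survives
for a time that grows like a power of the particle number. These statements
hold for all values of a coupling constant outside a set of vanishing
relative measure.
\end{abstract}

\maketitle

Lieb and Seiringer \cite{LS02} proved Bose-Einstein condensation (BEC) in the
ground state of a trapped gas in the Gross-Pitaevskii (GP) limit. Since then
the time-dependent GP equation has been derived \cite{ESY,P15,BOS}, the
evolving wave function has been approximated in norm \cite{COS}, and BEC has
been established on longer scales \cite{J26} and, in recent preprints, in the
thermodynamic limit \cite{OAI}. All of this concerns {\it repulsive}
potentials. Real atoms have a deep attractive well with many bound states, and
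their ground state is a solid. What is observed is a metastable gas, sometimes
with a negative scattering length \cite{Li}. This gap between the theorems and
the experiments has long been recognized \cite{LSSY,CDZ}. Here we prove that
the metastable condensate exists and that GP theory describes it.

Earlier results on attractive forces in three dimensions are of two kinds.
Some allow only a shallow negative part, which is dominated by the repulsion
and binds nothing \cite{Lee,JP}. Others soften the scaling so much that the
Born approximation holds \cite{P10}. As far as we know, no derivation in the
GP limit has allowed either a bound state or a negative scattering length.

The obstacle is that the energy no longer controls the state. In units set by
the trap, the whole gas has energy of order $N$, whereas the formation of a
single molecule releases an energy of order $N^2$. The gas survives only
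because a molecule needs three atoms to form, and such encounters occur at a
total rate of order $1/N$ \cite{FRS}. This estimate fails when a three-body
level lies at zero energy, and the loss is then resonantly enhanced
\cite{Kra}. One should therefore expect exceptional potentials. We do not try
to locate them, but show that they are rare.

With $\hbar=2m=1$ and $h=-\Delta+V$, the Hamiltonian on symmetric functions of
$N$ points in $\R^3$ is
\begin{equation}\label{ham}
H_g=\sum_{i=1}^N h_i+\sum_{i<j}N^2\,(v+gu)\big(N(x_i-x_j)\big).
\end{equation}
The external potential $V\ge0$ is smooth, and its derivatives of order two and
higher are bounded. This includes harmonic traps and $V=0$. The functions $v$
and $u$ are real and even, with
\begin{equation}\label{vu}
|v(x)|\le Cu(x),\qquad 0\le u(x)\le C(1+|x|)^{-6}.
\end{equation}
One may take $u=|v|$. Nothing is assumed about the sign or the size of $v$.

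Let $G=(-2\Delta)^{-1}$. We call $v$ {\it nonresonant} if $1+Gv$ is invertible
on $L^\infty(\R^3)$, i.e., if two particles have no resonance or bound state at
exactly zero energy. The scattering solution, which may have nodes, and the
scattering length $a\in\R$ are then
\[
f=(1+Gv)^{-1}1,\qquad 8\pi a=\int vf .
\]
The operator $G(v+gu)$ is compact, and it does not have the eigenvalue $-1$
when $g$ is not real. By the analytic Fredholm theorem, $v+gu$ is resonant only
for a discrete set of $g$.

Let $\phi$ be a normalized solution on $[0,T]$ of the GP equation
\begin{equation}\label{gp}
i\partial_t\phi=h\phi+8\pi a|\phi|^2\phi .
\end{equation}
Its linearization is
\begin{equation}\label{lin}
-i\partial_tA=LA+\bar MB,\qquad i\partial_tB=LB+MA,\qquad
L=h+16\pi a|\phi|^2,\quad M=8\pi a\phi^2 .
\end{equation}
Let $\Lambda\ge 2+T$ be a number that bounds, for $0\le t\le T$, the norm of the
solution operator of (\ref{lin}) on $L^2\oplus L^2$, as well as
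$(1+|x|)^{10}|\partial_t^j\partial_x^n\phi|$ for $j\le2$ and $|n|\le10$. Every
smooth, rapidly decreasing solution has such a $\Lambda$.

Let $(A^0,B^0)$ be the operator solution of (\ref{lin}) with initial value
$(1,0)$. We shall see that $k^0=B^0(A^0)^{-1}$ has a square integrable kernel.
On Fock space, with vacuum $\Omega$ and field operators $b_x,b_x^*$, put
\[
b_0=\int\bar\phi(x)b_x\,dx,\qquad W=e^{\sqrt N(b_0^*-b_0)},\qquad
S[k]=\half\int k(x,y)b_x^*b_y^*\,dx\,dy .
\]
With $P_N$ the projection onto $N$ particles, Bogoliubov's wave function is
$\Psi^{\rm B}(t)=P_NWe^{S[k^0]}\Omega$. We compare it with the true state
$\Psi_g(t)=e^{-itH_g}\phi(0)^{\otimes N}$, whose one-particle density matrix,
of trace $N$, is denoted by $\gamma_g(t)$.

\medskip
{\it THEOREM 1 (Persistence of Condensation). There is an absolute constant
$\alpha>0$ with the following property. Let $v$ be nonresonant, let
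$\Lambda\le N^\alpha$, and put $\delta=N^{-99/100}$. Then
\begin{equation}\label{main}
\frac1{2\delta}\int_{-\delta}^{\delta}\sup_{0\le t\le T}\Big\{
\Tr\Big|\frac{\gamma_g(t)}N-|\phi(t)\rangle\langle\phi(t)|\Big|
+\inf_{c\in\mathbb C}\big\|\Psi_g(t)-c\Psi^{\rm B}(t)\big\|\Big\}\,dg
\le CN^{-\alpha}.
\end{equation}
The constant $C$ depends only on $V$, on the constants in (\ref{vu}), and on
the norm of $(1+Gv)^{-1}$.}
\medskip

Thus every nonresonant potential leads to GP dynamics after a typical
modification of size $N^{-0.99}$. For $a<0$ this is a derivation of the
focusing GP equation, for as long as its solution stays smooth.

The first corollary takes the place of the ground state theorem of
\cite{LS02}. Let $\pgp$ be a real, normalized Schwartz solution of
$h\pgp+8\pi a(\pgp)^3=\mu\pgp$. We call it a {\it nondegenerate local
minimizer} if the forms
\[
L_-=h+8\pi a(\pgp)^2-\mu,\qquad L_+=h+24\pi a(\pgp)^2-\mu
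\]
are bounded below by a positive constant on the orthogonal complement of
$\pgp$. If $V\to\infty$ at infinity, the GP minimizer for $a\ge0$ has this
property, because it is the ground state of $L_-$ and $L_+\ge L_-$. So does its
continuation to small negative $a$.

\medskip
{\it COROLLARY 1 (Metastability of the Trapped Condensate). If $\pgp$ is a
nondegenerate local minimizer, then (\ref{main}) holds for large $N$ with
$\phi(t)=e^{-i\mu t}\pgp$ and $T=N^{\alpha/2}$.}
\medskip

{\it Proof.} It suffices to show that $\Lambda\le C(1+T)$. The functions
$X_\pm=e^{i\mu t}B\pm e^{-i\mu t}A$ satisfy $i\partial_tX_\pm=L_\mp X_\mp$. This
flow conserves $\langle X_+,L_+X_+\rangle+\langle X_-,L_-X_-\rangle$ and
$\langle\pgp,X_+\rangle$. Hence $X_+$ and the part of $X_-$ orthogonal to
$\pgp$ stay bounded in the form domain of $h$, and $\langle\pgp,X_-\rangle$
grows at most linearly. The adjoint flow is obtained by reversing time and
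exchanging $X_+$ with $X_-$. The bound $C(1+|t|)$ therefore holds also on the
dual of the form domain, and by interpolation on $L^2$. \hfill QED

The second corollary concerns a potential that does not change with $N$.

\medskip
{\it COROLLARY 2 (Almost Every Potential). Let $v+gu$ be nonresonant, with
scattering length $a(g)$, for all $g$ in a compact interval $I$. Let $\phi_g$
solve (\ref{gp}) with $a(g)$ in place of $a$, with a common initial value and
with $\Lambda$ independent of $g$ and $N$. Put
$d_N(g)=\sup_{t\le T}\Tr|\gamma_g(t)/N-|\phi_g(t)\rangle\langle\phi_g(t)||$.
Then $\int_Id_N\le CN^{-\alpha}$. For almost every $g\in I$, we have
$d_N(g)\le N^{-\alpha/4}$ for all $N$ outside a set of density zero. The same
is true with $T=N^{\alpha/2}$ for the GP minimizers, if $V\to\infty$ and
$a(g)\ge0$ on $I$.}
\medskip

{\it Proof.} Cover $I$ by $O(1/\delta)$ intervals of length $2\delta$, and apply
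Theorem 1 with $v$ replaced by the potential at each center. In the first case
$\phi_g(t)$ is Lipschitz in $g$, in $L^2$, by Gronwall's inequality. In the
second case the minimizer is Lipschitz in $g$ by the implicit function theorem,
and the initial product states within one interval differ by
$O(\sqrt N\delta)$. This gives the bound on the integral. It follows that
$\sum_NN^{-1+\alpha/2}d_N(g)<\infty$ for almost every $g$, which implies the
remaining claim. \hfill QED

We now fix some notation and sketch the argument. Four lemmas follow, and then
the proof of Theorem 1.

Put
\[
K=N^{1/100},\qquad\delta=K/N,\qquad\tau=K^{-3/4},\qquad m=N^\beta ,
\]
where $\beta>0$ is a small absolute constant and $\alpha$ is much smaller than
$\beta$. We take $N$ large. We write $X\lesssim Y$, or $X=O(Y)$, if
$|X|\le Cm^{C'}Y$ with an absolute exponent $C'$ that does not depend on
$\alpha$ or $\beta$. Such a factor absorbs powers of $\Lambda$, and it is
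smaller than $K^{1/100}$ once $\beta$ is small. The exponents in expressions
$\Lambda^C$ are absolute as well.

The symbol $\|\cdot\|$ denotes the $L^2$ norm, also for kernels, and
$\|\cdot\|_\op$ the operator norm. For a pair of points, $r=x-y$ and
$X=(x+y)/2$, so that $\Delta_x+\Delta_y=2\Delta_r+\half\Delta_X$. We use the
scalings $F_N(r)=N^2F(Nr)$ and $F^N(r)=F(Nr)$. For $\mu\ge1$ the kernel
$G_\mu(r)$ of $(-2\Delta+\mu^2)^{-1}$ satisfies
\begin{equation}\label{yuk}
\|(1+r^2)G_\mu\|\le C\mu^{-1/2},\qquad|G_\mu(r)-G(r)|\le C\mu .
\end{equation}

Let $p=|\phi\rangle\langle\phi|$, $q=1-p$ and $\cN_\perp=\sum_iq_i$. Write
$u_{ij}=u_N(x_i-x_j)$, $v_{ij}=v_N(x_i-x_j)$ and $f_{ij}=f^N(x_i-x_j)$. Then
$H_g=H_0+gU$ with $U=\sum_{i<j}u_{ij}$. For symmetric $\psi$ define
\[
D(\psi)^2=(N-1)\big\|u_{12}^{1/2}(1-f_{12}p_1p_2)\psi\big\|^2,\qquad
\|\psi\|_+^2=\|\psi\|^2+N\|u_{12}^{1/2}\psi\|^2 .
\]
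The quantity $D$ measures how far a close pair is from the scattering solution.
Since $\|u_{12}^{1/2}p_1\|_\op\lesssim N^{-1/2}$, we have
$D(\psi)\lesssim\|\psi\|_+\lesssim\|\psi\|+D(\psi)$. Finally,
\[
e(t)=\half\Big(\int uf^2\Big)\int|\phi(t)|^4
\]
is the derivative in $g$ of the GP energy per particle.

{\it Outline of Proof:} We construct an approximate solution that treats all
two-body collisions correctly (Lemmas 1 and 2). Its error comes from three-body
encounters. This error is not small in norm, but it is bounded as a functional
by $D$. For real $g$ we have no control of $D$.

For ${\rm Im}\,g=-\delta$, however, the interaction absorbs close pairs, and the
loss of norm does control $D$. The condensate itself is absorbed at the rate
$\delta Ne$, which has to be subtracted. Lemma 3 shows that what remains is
$\half KD^2$, up to a time derivative and a term due to depletion. Lemma 4
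deduces that the absorbing dynamics follows the approximate solution.

To return to real $g$ we use unitarity. It expresses the {\it square} of the
distance between the true and the approximate solution {\it linearly} in the
true solution, and hence through an analytic function of $g$. The average over
$g$ can then be computed on the line ${\rm Im}\,g=-\delta$. This is a variant of
the spectral averaging used for random operators \cite{avg}. {\it (End of
Outline.)}

The Riccati equation in the first lemma goes back to Wu \cite{Wu}.

\medskip
{\it LEMMA 1 (Pair Function). The kernel $k^0$ is symmetric, with
$\|k^0\|_\op^2\le1-\Lambda^{-2}$ and $\|k^0\|\le C\Lambda^C$. Let
$\kappa(x,y)=-8\pi aG_m(r)\phi(X)^2$. There is a symmetric kernel $\rho$, with
$\rho(0)=0$, such that $k=\kappa+\rho$ solves
\begin{equation}\label{ric}
i\partial_tk=Lk+kL+M+k\bar Mk
\end{equation}
on $[0,T]$, and
\[
\|k-k^0\|\le C\Lambda^2m^{-1/2},\qquad
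\|\rho\|_{H^2}+\|V(x)\rho\|+\|\partial_t\rho\|\lesssim1 .
\]}

{\it Proof.} Equation (\ref{lin}) conserves $A^*A-B^*B$, and for two solutions it
conserves $B^{\sf T}A'-A^{\sf T}B'$, where ${\sf T}$ denotes the transpose. The
first fact also holds for the adjoint of the solution operator. Hence $A^0$ is
invertible with $\|(A^0)^{-1}\|_\op\le1$, the operator $k^0$ is symmetric, and
$1-k^{0*}k^0=(A^0A^{0*})^{-1}\ge\Lambda^{-2}$.

The kernel $-2\Delta_r\kappa$ equals $-M-m^2\kappa$. Therefore (\ref{ric}) is
equivalent to
\begin{equation}\label{rho}
i\partial_t\rho=(L+\kappa\bar M)\rho+\rho(L+\bar Mk)+F,
\end{equation}
where, with $V'=V+16\pi a|\phi|^2$,
\[
F=\big(-m^2-\half\Delta_X+V'(x)+V'(y)-i\partial_t\big)\kappa+\kappa\bar M\kappa,
\qquad\|F\|+\|\partial_tF\|\lesssim1 .
\]
This semilinear equation in $L^2(\R^6)$ has a symmetric solution, continuously
differentiable in $t$, for as long as $\|\rho\|$ stays bounded.

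Let $A$ solve $-i\partial_tA=(L+\bar Mk)A$ with $A(0)=1$. Then $(A,kA)$ solves
(\ref{lin}). Since $\|\kappa\|_\op\le C\Lambda^2m^{-2}$ is small, we get
$\|A\|_\op\le2\Lambda$, and the first conservation law gives
$\|A^{-1}\|_\op\le2$. By (\ref{rho}),
\[
i\partial_t(\rho A)=(L+\kappa\bar M)\rho A+FA .
\]
As $T\|\kappa\bar M\|_\op\le1$, this gives $\|\rho\|\lesssim1$ on all of $[0,T]$.
Differentiating (\ref{rho}) shows that $\dot\rho=\partial_t\rho$ satisfies
$i\partial_t(A^{\sf T}\dot\rho A)=A^{\sf T}F_1A$ with $\|F_1\|\lesssim1$. Also
$\dot\rho(0)=-iF(0)$, so $\|\dot\rho\|\lesssim1$. Now (\ref{rho}) bounds
$\|(h_x+h_y)\rho\|$. This controls $\|\rho\|_{H^2}$ and $\|V\rho\|$, because
$V\ge0$ and $\Delta V$ is bounded.

The second conservation law reads $A^{\sf T}(k-k^0)A^0=\kappa(0)$, which gives
the bound on $k-k^0$. The same argument with $m$ replaced by $C\Lambda^3$ gives
$\|k^0\|\le C\Lambda^C$. \hfill QED

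We need two facts about Fock space, whose number operator we call $\cN$. If $P$
is a polynomial of bounded degree in the $b_x^*$, let $\|P\|$ be the sum of the
$L^2$ norms of its kernels. From Lemma 1 and the formula
$\|e^{\lambda\cN}e^{S[k']}\Omega\|^2=\det(1-e^{4\lambda}k'^*k')^{-1/2}$ we obtain
a $\lambda_0\ge c\Lambda^{-C}$ such that
$\|e^{\lambda_0\cN}e^{S[k']}\Omega\|\le2\|e^{S[k^0]}\Omega\|$ whenever
$\|k'-k^0\|\le\lambda_0$. For such $k'$, therefore,
\begin{equation}\label{gauss}
\big\|(\cN+1)e^{\delta\cN}Pe^{S[k']}\Omega\big\|
\le C\Lambda^C\|P\|\,\|e^{S[k^0]}\Omega\| .
\end{equation}

The second fact is a variant of an estimate in \cite{RS}. For every $n$ and
every Fock vector $\Xi$,
\begin{equation}\label{proj}
\|P_nW\Xi\|^2\le3N^{-1/2}\|(\cN+1)^{1/2}\Xi\|^2 .
\end{equation}
Since $W$ acts only on the mode $\phi$, it suffices to prove this for one mode.
Let $c_l$, $d_l$, $d_l'$ be the components of $W\Xi$, $Wb_0\Xi$, $Wb_0^*\Xi$, and
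put $j_l=\sqrt{l+1}\,{\rm Re}\,\bar c_lc_{l+1}$, $j_{-1}=0$. Then
\[
j_l=\sqrt N|c_l|^2+{\rm Re}\,\bar c_ld_l,\qquad
j_{l-1}=\sqrt N|c_l|^2+{\rm Re}\,\bar c_ld_l' .
\]
Subtracting and summing gives $|j_l|\le\|c\|(\|d\|+\|d'\|)$, and (\ref{proj})
follows.

The approximate solution has a quadratic and a cubic term in the exponent, as
in the norm approximation for repulsive potentials \cite{COS}.

\medskip
{\it LEMMA 2 (Approximate Solution). There are symmetric $N$-particle functions
$\Phi_g(t)$, analytic in the disc $|g|<2K^2/N$, such that
$R_g=(H_g-gNe-i\partial_t)\Phi_g$ satisfies
\begin{equation}\label{res}
\big|\langle\psi,e^{\lambda\cN_\perp}R_g\rangle\big|
\lesssim D(\psi)+N^{-1/3}\|\psi\|
\end{equation}
for all symmetric $\psi$ and all $\lambda\in[-\delta,\delta]$. Moreover,
\begin{equation}\label{close}
\|\Phi_g(0)-\phi(0)^{\otimes N}\|+\inf_c\|\Phi_g(t)-c\Psi^{\rm B}(t)\|
+\|q_1\Phi_g(t)\|\le C\Lambda^Cm^{-1/2}.
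\end{equation}}

{\it Proof.} (i) {\it The quadratic term.} Let $f_1=(1+Gv)^{-1}G(uf)$ and
$\sigma_1=uf-vf_1$, so that $f_1=G\sigma_1$. Since $1=f+G(vf)$, we have
$\int\sigma_1=\int uf^2$. Put $\sigma=vf+g\sigma_1$ and $f_g=1-G\sigma=f-gf_1$.
Then
\begin{equation}\label{sigma}
(v+gu)f_g=\sigma-g^2uf_1,\qquad|\sigma|\le Cu,\qquad
\int\sigma=8\pi a+g\int uf^2 .
\end{equation}
With $s(r)=N^3\sigma(Nr)$, define
\[
\tilde k=\rho-(G_m*s)(r)\,\phi(X)^2,\qquad S_2=S[\tilde k].
\]
We have $\|(1+r^2)(G_m(\cdot-z)-G_m)\|\lesssim|z|^{1/2}+|z|^2$. Integrating this
against $|s(z)|$ gives
\begin{equation}\label{diff}
\|(1+r^2)(G_m*s-8\pi aG_m)\|\lesssim N^{-1/2}.
\end{equation}
In particular $\|\tilde k-k\|\lesssim N^{-1/2}$, and (\ref{gauss}) applies to
$\tilde k$. Lemma 1, Sobolev's inequality and the bound
$\int|\hat s(p)|^2p^{-2}dp\le CN$ give
\begin{equation}\label{kb}
\|\tilde k\|_{H^1}\lesssim\sqrt N,\qquad
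\|(1+V)\tilde k\|+\|\partial_t\tilde k\|+\|(\nabla_x+\nabla_y)\tilde k\|
+\sup_x\|\tilde k(x,\cdot)\|\lesssim1 .
\end{equation}
Since $G*s=N(1-f_g^N)$, it follows from (\ref{yuk}) that
\begin{equation}\label{knear}
\tilde k=\big(N(f_g^N(r)-1)+O(1)\big)\phi(X)^2+\rho .
\end{equation}

(ii) {\it The cubic term.} Let $\xi(X,z)=\phi(X)\tilde k(X,z)$ and
\[
\ell=-N^{-1/2}(1-\Delta_x-\Delta_y-\Delta_z)^{-1}\big[s(r)\xi(X,z)\big],\qquad
S_3=\int\ell(x,y,z)\,b_x^*b_y^*b_z^* .
\]
In Fourier variables,
\begin{equation}\label{lhat}
|\hat\ell(p_1,p_2,p_3)|\le
\frac{CN^{-1/2}\,|\hat\xi(p_1+p_2,p_3)|}{1+p_1^2+p_2^2+p_3^2}.
\end{equation}
We claim that
\begin{equation}\label{lb}
\|(1+V(x)+V(y)+V(z))\ell\|+\|\partial_t\ell\|\lesssim N^{-1/2}.
\end{equation}
Without the weight, this follows from (\ref{kb}) and (\ref{lhat}), where only
$\|s\|_1$ enters. The weight passes through the exponentially decaying kernel of
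the resolvent, because $1+V(x)\le C(1+V(x'))(1+|x-x'|^2)$, and
$\|(1+r^2)s\|_1\le C$.

Next we estimate restrictions of $\ell$. The restriction to any of the subspaces
$x={\rm const}$, $z={\rm const}$ or $x-z={\rm const}$ satisfies
\begin{equation}\label{trace}
\|\ell|_{\rm subspace}\|\le CN^{-1/2}\|\xi\|_{H^1}\lesssim1 .
\end{equation}
Indeed, the restriction amounts to integrating (\ref{lhat}) over one momentum
$p'$. In the three cases take $(p',p)=(p_1+p_2,p_2)$, $(p_3,p_1)$, $(p_3,p_2)$,
and hold $p_3$, $p_1+p_2$, $p_1+p_2+p_3$ fixed, respectively. Then $\hat\xi$ does
not depend on $p$. The kernel $(p^2+p'^2)^{-1}|p'|^{-1}$, familiar from the
theory of point interactions \cite{DFT}, is bounded on $L^2(\R^3)$ by Schur's
test with the function $|p|^{-3/2}$. This proves (\ref{trace}).

At fixed $r$, let $P$ be the momentum dual to $X$, and use (\ref{yuk}) with
$\mu^2=1+P^2/2+p_3^2$. This gives
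\begin{equation}\label{lnear}
\ell=\sqrt N\,(f_g^N(r)-1)\,\xi+\ell',\qquad
|\hat\ell'(r;P,p_3)|\le CN^{-1/2}\mu\,|\hat\xi(P,p_3)| .
\end{equation}
Put $\ell''(x,y,z)=\ell'(x,y,z)+\ell(x,z,y)+\ell(y,z,x)$. For every fixed $r$,
\begin{equation}\label{lpp}
\|\ell''\|_{L^2(dX\,dz)}\lesssim1,\qquad
\Big\|\int\bar\phi(x)\bar\phi(y)\ell''\,dX\Big\|_{L^2(dz)}\lesssim N^{-1/2}.
\end{equation}
The first bound follows from (\ref{trace}) and (\ref{lnear}). In the second, the
term $\ell'$ is estimated by $\mu\le C(1+|P|)(1+|P+p_3|)$, the smoothness of
$\phi$, and the bound on $(\nabla_x+\nabla_y)\tilde k$. For the other two terms
we apply Schwarz's inequality in $p_3$ to (\ref{lhat}), using that
$(1+p_3^2)^{-1}$ is square integrable and that
$X\mapsto\bar\phi(x)\bar\phi(y)$ has an integrable Fourier transform.

(iii) {\it The equation.} Extend $H_g$ to Fock space, keeping the parameter $N$
in the potential fixed. Let $\cC_{xy}=(b_x+\sqrt N\phi(x))(b_y+\sqrt N\phi(y))$.
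By (\ref{gp}), the operator $\cH=W^*(H_g-i\partial_t)W$ equals
\[
\int b_x^*hb_x-i\partial_t
-8\pi a\sqrt N\int|\phi|^2(\phi\,b_x^*+\bar\phi\,b_x)
+\half\int(v+gu)_N(r)\,\cC_{xy}^*\cC_{xy},
\]
up to a real scalar independent of $g$. Let $S=S_2+S_3$, and put
$\zeta_x=[b_x,S_2]$ and $\theta_x=[b_x,S_3]$. Formally,
$\cH e^S\Omega=\cR e^S\Omega$, where $\cR$ is, up to the same scalar, the
following polynomial in the $b^*$:
\begin{equation}\label{cR}
\Big[\int b_x^*hb_x,S\Big]-i\partial_tS
-8\pi a\sqrt N\int|\phi|^2\big(\phi\,b_x^*+\bar\phi\,(\zeta_x+\theta_x)\big)
+\half\int(v+gu)_N\,\cC_{xy}^*\cX_{xy}.
\end{equation}
Here
\[
\cX_{xy}=(\sqrt N\phi(x)+\zeta_x+\theta_x)(\sqrt N\phi(y)+\zeta_y+\theta_y)
+\tilde k(x,y)+[b_x,\theta_y].
\]

For polynomials $Y_{xy}$ define $\|Y\|_u^2=N\int u_N(r)\|Y_{xy}\|^2dx\,dy$. By
(\ref{vu}),
\[
\|Y\|_u\le C\sup_r\,(1+N|r|)^{-1}\Big(\int\|Y_{xy}\|^2dX\Big)^{1/2}.
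\]
Call a polynomial {\it admissible} if it has the form
\begin{equation}\label{adm}
\int u_N(r)\big(\cC^*_{xy}-Nf^N(r)\bar\phi(x)\bar\phi(y)\big)Y_{xy}+P,
\qquad\|Y\|_u\lesssim1,\quad\|P\|\lesssim N^{-1/3}.
\end{equation}
Write $\equiv$ for equality up to admissible polynomials and scalars that do not
depend on $g$. We show that
\begin{equation}\label{claim}
\cR\equiv gNe .
\end{equation}

Let $\cM_X=N\phi(X)^2+2\sqrt N\phi(X)\zeta_X$. By (\ref{knear}) and
(\ref{lnear}),
\[
\cX_{xy}=f_g^N(r)\cM_X+Y^{(0)}+Y^{(1)}+Y^{(2)}+Y^{(3)},
\]
where
\begin{align*}
Y^{(0)}&=N\big(\phi(x)\phi(y)-\phi(X)^2\big)+O(1)\phi(X)^2+\rho(x,y),\\
Y^{(1)}&=\sqrt N\big(\phi(x)\zeta_y+\phi(y)\zeta_x-2\phi(X)\zeta_X\big)
+2\int\ell''(x,y,z)b_z^*\,dz,\\
Y^{(2)}&=\zeta_x\zeta_y+\sqrt N\big(\phi(x)\theta_y+\phi(y)\theta_x\big),\\
Y^{(3)}&=\zeta_x\theta_y+\zeta_y\theta_x+\theta_x\theta_y .
\end{align*}
We have $\|Y^{(j)}\|_u\lesssim1$ for each $j$. For $j=0$ this is the trace
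theorem for $\rho\in H^2$. For $j=1$ it follows from
$\|\tilde k\|_{H^1}\lesssim\sqrt N$ and (\ref{lpp}). For $j=2,3$ we use
(\ref{kb}), (\ref{lb}), and the bound $\sup_x\|\theta_x\|\lesssim1$ given by
(\ref{trace}). These even give $\|Y^{(3)}\|_u\lesssim N^{-1/2}$.

In the contribution of these four terms to (\ref{cR}) we may therefore replace
$\cC^*_{xy}$ by $Nf^N\bar\phi(x)\bar\phi(y)$. The function $N(v+gu)_Nf^N$, like
$s$, has integral $8\pi a+O(|g|)$, bounded $L^1$ norm, and first absolute moment
$O(1/N)$. Note also that $\sqrt N|g|\lesssim N^{-1/3}$. The term $Y^{(0)}$ now
gives a scalar whose dependence on $g$ is $O(|g|)$. The terms $Y^{(1)}$ and
$Y^{(3)}$ give $O(N^{-1/2})$. For the first part of $Y^{(1)}$, one sees this by
changing variables so that the shift by $r/2$ falls on $\phi$; for the second
part it is (\ref{lpp}). Only $Y^{(2)}$ remains, and it contributes
\begin{equation}\label{c1}
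4\pi a\int\bar\phi^2\zeta_x^2+8\pi a\sqrt N\int|\phi|^2\bar\phi\,\theta_x .
\end{equation}

In the contribution of $f_g^N\cM$ we use (\ref{sigma}). The term with $g^2$ is
admissible, since $\|g^2\cM\|_u\lesssim K^4/N$. Expanding $\cC^*$ in the other
term, we get
\begin{align}
\frac1{2N}\int s\,\cM_X\cC_{xy}^*\equiv{}&
\half\int s\,\phi(X)^2b_x^*b_y^*+N^{-1/2}\int s\,\phi(X)\zeta_Xb_x^*b_y^*
+16\pi a\int|\phi|^2\zeta_xb_x^*\nonumber\\
&+8\pi a\sqrt N\int|\phi|^2(\phi\,b_x^*+\bar\phi\,\zeta_x)+gNe .\label{c2}
\end{align}

The terms with the factor $8\pi a\sqrt N$ in (\ref{c1}) and (\ref{c2}) cancel
those in (\ref{cR}). The remaining quadratic terms add up to $S[k']$, with
\[
k'=L\tilde k+\tilde kL+s(r)\phi(X)^2+\tilde k\bar M\tilde k-i\partial_t\tilde k .
\]
Since $(-2\Delta+m^2)G_m*s=s$, the term $s\phi^2$ cancels. What is left is
(\ref{rho}) with $8\pi aG_m$ replaced by $G_m*s$, so $\|k'\|\lesssim N^{-1/2}$ by
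(\ref{diff}). By the definition of $\ell$, the cubic terms have the kernel
$(V(x)+V(y)+V(z)-1-i\partial_t)\ell$, which is $O(N^{-1/2})$ by (\ref{lb}). This
proves (\ref{claim}).

(iv) {\it Truncation and normalization.} We replace $e^{S_3}$ by $E(S_3)$, where
$E(z)=\sum_{j\le4}z^j/j!$. Write $\cR=\cR_0+\cR_1+\cR_2$, according to the number
of factors $\ell$. Then, exactly,
\[
\cH\,E(S_3)e^{S_2}\Omega=\big(\cR_0E(S_3)+\cR_1E'(S_3)+\cR_2E''(S_3)\big)
e^{S_2}\Omega .
\]
We have $\|\cR_1\|+\|\cR_2\|\lesssim N$, because $\|s\|\le CN^{3/2}$ and
$\|\int u_N\cC^*Y\|\lesssim\sqrt N\|Y\|_u$. The polynomials $E'(S_3)$ and
$E''(S_3)$ differ from $E(S_3)$ by $O(N^{-3/2})$. So the bracket equals
$\cR E(S_3)$ up to an admissible polynomial.

Let $\Xi_g=n(t)E(S_3)e^{S_2}\Omega$, where $n(t)>0$ is independent of $g$ and is
chosen so that $\|\Xi_0\|=1$. By (\ref{gauss}), $n\|e^{S[k^0]}\Omega\|$ is close
to 1. We have shown that
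\[
\cH\,\Xi_g=(\vartheta(t)+gNe)\Xi_g+Q\,ne^{S_2}\Omega ,
\]
with $Q$ admissible and $\vartheta$ independent of $g$.

At $g=0$ the number $\langle\Xi_0,\cH\Xi_0\rangle$ is real. The formula for $\cX$
shows that the vector-valued function $(\cC_{xy}-Nf^N\phi(x)\phi(y))\Xi_0$ has
norm $\|\cdot\|_u\lesssim\sqrt N$. Hence
$|\langle\Xi_0,Qne^{S_2}\Omega\rangle|\lesssim N^{-1/3}$, and therefore
$|{\rm Im}\,\vartheta|\lesssim N^{-1/3}$. We absorb ${\rm Im}\,\vartheta$ into
$Q$. We remove ${\rm Re}\,\vartheta$ by multiplying $n(t)$ by a phase that equals
1 at $t=0$.

(v) {\it Projection.} Put $\Phi_g=c_NP_NW\Xi_g$, where the constant
$c_N\le CN^{1/4}$ is defined by $c_NP_NW\Omega=\phi^{\otimes N}$. The operator
$\cN_\perp$ commutes with $W$ and $P_n$, and $\cN_\perp\le\cN$. Thus
(\ref{close}) follows from (\ref{gauss}), (\ref{proj}) and (\ref{lb}), by
differentiating $e^{S[k']}$ along the segment from $k^0$ to $\tilde k$.

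For (\ref{res}), write $Q$ as in (\ref{adm}). The term $P$ is estimated directly
by (\ref{gauss}) and (\ref{proj}). In the other term we use
$W\cC^*_{xy}=b_x^*b_y^*W$, and replace the factor $N$ by $b_0^{*2}$. Since
$W^*(b_0^{*2}-N)W=2\sqrt Nb_0^*+b_0^{*2}$, the error has norm
$O(N^{-1/2}\|Y\|_u)$. We are left with
\[
\int u_N(r)\big\langle\big(b_xb_y-f^N\phi(x)\phi(y)b_0^2\big)
e^{\lambda\cN_\perp}\psi,\ c_NP_{N-2}WY_{xy}\,ne^{S_2}\Omega\big\rangle\,dx\,dy .
\]
For $\lambda=0$ this is $O(D(\psi))$ by Schwarz's inequality, because
\[
\int u_N\big\|\big(b_xb_y-f^N\phi(x)\phi(y)b_0^2\big)\psi\big\|^2=ND(\psi)^2 .
\]
For general $\lambda$ we move $e^{\lambda\cN_\perp}$ to the second factor, where
(\ref{gauss}) controls it. This changes $b_x$ into
$e^\lambda b_x+(1-e^\lambda)\phi(x)b_0$, and adds only $O(|\lambda|\,\|\psi\|)$.
\hfill QED

The correction $Z$ in the next lemma is of the kind that Pickl \cite{P15} uses
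to count excited particles. Here no control of the kinetic energy is available,
and none is needed. Write $\dot Z=\partial_tZ+i[H_0,Z]$.

\medskip
{\it LEMMA 3 (Rate of Absorption). There is a self-adjoint operator $Z(t)$, with
$\|Z\|_\op\lesssim N^{-1/6}$ and $\|Z\psi\|_+\lesssim N^{-1/6}\|\psi\|_+$, such
that for symmetric $\psi$
\[
\Big\langle\psi,\Big(\frac UN-e\Big)\psi\Big\rangle
=\half D(\psi)^2+\langle\psi,\dot Z\psi\rangle
+O\big(\|\psi\|\,\|q_1\psi\|+N^{-1/6}\|\psi\|_+^2\big).
\]}

{\it Proof.} Let $\nu=N^{1/3}$ and $w=G_\nu*(\sigma_1)_N$, with $\sigma_1$ and
$f_1$ as above. By (\ref{yuk}),
\[
\|(1+r^2)w\|\le CN^{-7/6},\qquad|w-f_1^N|\le CN^{-2/3}.
\]
Put $\Theta(x,y)=w(r)\phi(X)^2$ and
\[
\Pi=|\Theta\rangle\langle\phi\otimes\phi|,\qquad
Z=\frac1N\sum_{i<j}(-i\Pi_{ij}+i\Pi_{ij}^*).
\]
Integrating first over $x_2$ and then over $x_1$, we find
\begin{equation}\label{pi}
\|\Pi\|_\op\lesssim N^{-7/6},\qquad
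\|u_{13}^{1/2}\Pi_{12}\|_\op+\|u_{13}^{1/2}\Pi_{12}^*\|_\op
\lesssim N^{-1/2}N^{-7/6}.
\end{equation}
Since $w$ is bounded, we also have
$\|u_{12}^{1/2}\Pi_{12}\|_\op+\|u_{12}^{1/2}\Pi_{12}^*\|_\op\lesssim N^{-1/2}$.
The two bounds on $Z$ follow by sorting the pairs $\{i,j\}$ according to their
intersection with $\{1,2\}$.

By symmetry,
\[
\langle\psi,\dot Z\psi\rangle
=(N-1)\,{\rm Re}\,\langle\psi,([H_0,\Pi_{12}]-i\partial_t\Pi_{12})\psi\rangle .
\]
The commutators with the $2(N-2)$ potentials $v_{1j},v_{2j}$, $j\ge3$, contribute
$O(N^{-1/6}\|\psi\|_+^2)$ by (\ref{pi}). So do $\Pi_{12}(h_1+h_2+v_{12})$ and
$\partial_t\Pi_{12}$. For the remaining term we have
\[
(h_1+h_2+v_{12})\Theta=\big((uf)_N-\nu^2w+v_N(w-f_1^N)\big)\phi(X)^2+\Theta',
\qquad\|\Theta'\|\lesssim N^{-7/6}.
\]
With the same accuracy we can drop $\Theta'$ and $v_N(w-f_1^N)$, and replace
$\phi(X)^2$ by $\phi(x)\phi(y)$ in the first term.

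Now let $\Gamma=N\nu^2\Theta$ and $\Pi^\Gamma=N\nu^2\Pi$. The function $N\nu^2w$
has integral $\int uf^2$, bounded $L^1$ norm, and first absolute moment
$O(1/\nu)$. Hence
\[
\|\Gamma\|_\op\lesssim1,\qquad\|\Gamma\|^2\lesssim N,\qquad
\langle\phi\otimes\phi,\Gamma\rangle=2e+O(1/\nu).
\]
Insert $1=p_1p_2+p_1q_2+q_1$ to the left of $\Pi^\Gamma_{12}$. The first term
gives $(2e+O(1/\nu))\|p_1p_2\psi\|^2$, and
$0\le\|\psi\|^2-\|p_1p_2\psi\|^2\le2\|q_1\psi\|^2$. The second is at most
$\|\Gamma\|_\op\|\psi\|\,\|q_1\psi\|$. For the third we use symmetry:
\[
|\langle\psi,q_1\Pi^\Gamma_{12}\psi\rangle|
\le\|q_1\psi\|\,\Big\|\frac1{N-1}\sum_{j\ge2}\Pi^\Gamma_{1j}\psi\Big\|
\le\|q_1\psi\|\,\|\psi\|\Big(\|\Gamma\|_\op^2+\frac{\|\Gamma\|^2}{N-1}\Big)^{1/2}.
\]
Up to the stated error, we have proved that
\[
\langle\psi,\dot Z\psi\rangle
=(N-1)\,{\rm Re}\,\langle\psi,u_{12}f_{12}p_1p_2\psi\rangle-2e\|\psi\|^2 .
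\]
Expanding the square in $D$ gives, up to the same error,
\[
\half D(\psi)^2=\frac1N\langle\psi,U\psi\rangle
-(N-1)\,{\rm Re}\,\langle\psi,u_{12}f_{12}p_1p_2\psi\rangle+e\|\psi\|^2 .
\]
Adding these two identities proves the lemma. \hfill QED

Fix an interval $I=[t_0,t_1]\subset[0,T]$ of length at most $\tau$. Let $\eta_g$
solve
\begin{equation}\label{eta}
i\partial_t\eta_g=(H_g-gNe)\eta_g+R_g,\qquad\eta_g(t_0)=0 ,
\end{equation}
so that $\Phi_g+\eta_g$ solves the equation without source. Since $U$ is bounded
for fixed $N$, the function
\[
J(g)=\int_I\langle R_{\bar g}(t),\eta_g(t)\rangle\,dt
\]
is analytic for $|g|<2K^2/N$. (Scalar products are antilinear in the first
entry.)

\medskip
{\it LEMMA 4 (Absorbing Dynamics). If ${\rm Im}\,g=-\delta$ and
$|{\rm Re}\,g|\le K\delta$, then $|J(g)|\lesssim|I|/K$.}
\medskip

{\it Proof.} Depleted states may be absorbed more slowly than the condensate, so
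we suppress them by a weight. Let
\[
\lambda(t)=\delta\,\tau^{-1/2}(t-t_0)\le\delta\sqrt\tau,\qquad
\psi=e^{-\lambda\cN_\perp}\eta_g .
\]
Up to a scalar, $e^{-\lambda\cN_\perp}$ is the product of the operators
$1+(e^\lambda-1)p_i$. The operators $hp$ and $\partial_tp$ are bounded, and
$\|u_{12}^{1/2}p_1\|_\op\lesssim N^{-1/2}$. Conjugating each term of (\ref{ham})
therefore gives
\[
i\partial_t\psi=\big(H_0+g(U-Ne)-i\delta\tau^{-1/2}\cN_\perp+{\mathcal E}\big)\psi
+e^{-\lambda\cN_\perp}R_g,\qquad
|\langle\psi',{\mathcal E}\psi\rangle|\lesssim K\sqrt\tau\,\|\psi'\|_+\|\psi\|_+ .
\]
The differentiations below are legitimate because, for fixed $N$, everything is
bounded except $\sum_ih_i$, which has bounded commutators with $\cN_\perp$ and
$Z$.

Write $D=D(\psi)$. By (\ref{res}),
\begin{align*}
\frac d{dt}\|\psi\|^2={}&-2K\Big\langle\psi,\Big(\frac UN-e\Big)\psi\Big\rangle
-\frac{2K}{\sqrt\tau}\|q_1\psi\|^2
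+O\big(K\sqrt\tau\,\|\psi\|_+^2+D+N^{-1/3}\|\psi\|\big).
\end{align*}
All terms of the generator other than $H_0$ are $O(K^2)$ as forms in the norm
$\|\cdot\|_+$. Hence
\[
\frac d{dt}\langle\psi,Z\psi\rangle=\langle\psi,\dot Z\psi\rangle
+N^{-1/6}\,O\big(K^2\|\psi\|_+^2+\|\psi\|_+\big).
\]
The quantity $y=\|\psi\|^2+2K\langle\psi,Z\psi\rangle$ lies between
$\half\|\psi\|^2$ and $2\|\psi\|^2$. By Lemma 3, the terms with $\dot Z$ cancel
in its derivative:
\[
\frac{dy}{dt}=-KD^2-\frac{2K}{\sqrt\tau}\|q_1\psi\|^2
+O\Big(K\|\psi\|\,\|q_1\psi\|+K\sqrt\tau\,(D^2+\|\psi\|^2)+D
+KN^{-1/6}\|\psi\|\Big).
\]
Completing squares, we obtain
\[
\frac{dy}{dt}+\frac K2D^2\le O(K\sqrt\tau)\,y+O(1/K).
\]
Since $K\tau^{3/2}=K^{-1/8}$, Gronwall's inequality gives
\[
\sup_I\|\psi\|^2+K\int_ID^2\,dt\lesssim|I|/K .
\]
Finally $J(g)=\int_I\langle e^{\lambda\cN_\perp}R_{\bar g},\psi\rangle\,dt$. By
(\ref{res}) and Schwarz's inequality,
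$|J(g)|\lesssim\int_I(D+N^{-1/3}\|\psi\|)\,dt\lesssim|I|/K$. \hfill QED

{\it Proof of Theorem 1.} For real $g$ the Hamiltonian is self-adjoint, and
(\ref{eta}) gives $\|\eta_g(t_1)\|^2=-2\,{\rm Im}\,J(g)$. Therefore
\[
\int_{-\delta}^\delta\|\eta_g(t_1)\|^2dg
\le C\,\Big|\int_{-K\delta}^{K\delta}\exp(-g^2/\delta^2)\,J(g)\,dg\Big| .
\]
We deform the path of integration into the other three sides of the rectangle
$|{\rm Re}\,g|\le K\delta$, $-\delta\le{\rm Im}\,g\le0$. On the lower side
Lemma 4 applies. On the vertical sides the Gaussian is at most $\exp(1-K^2)$.
There it suffices to know that $|J|\lesssim|I|N^3\exp(K)$, which follows from
$U\ge0$, from $\tau\sup_te(t)\le1$, and from the bound $\|R_g\|\lesssim N^{3/2}$
contained in (\ref{res}).

Let ${\mathcal U}_g(t)$ be the unitary propagator of $H_g-gNe$, which equals
$e^{-itH_g}$ up to a phase. Put $X_g(I)=\int_I{\mathcal U}_g(t)^{-1}R_g(t)\,dt$,
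so that $\|X_g(I)\|=\|\eta_g(t_1)\|$. We have proved that
\begin{equation}\label{step}
\frac1{2\delta}\int_{-\delta}^\delta\|X_g(I)\|^2dg\lesssim\frac{|I|}K
\qquad\text{whenever }|I|\le\tau .
\end{equation}
By Duhamel's formula,
$\|{\mathcal U}_g(t)\Phi_g(0)-\Phi_g(t)\|=\|X_g([0,t])\|$.

Divide $[0,T]$ into $\lceil T/\tau\rceil$ equal intervals, and bisect these
$\lceil3\log_2N\rceil$ times. Any interval $[0,t]$ is a union of intervals of the
original partition, at most one interval from each generation of bisections,
and a remainder of length at most $N^{-3}$. We estimate these parts in the
$L^2$ norm of the average over $g$, using (\ref{step}). The sum over the original
partition is $O(\tau^{-1}(\tau/K)^{1/2})$. Within one generation we bound the
maximum by the root of the sum of the squares, which is $O(K^{-1/2})$. The
remainder is $O(N^{-3/2})$. Since $\tau K=K^{1/4}$, this gives
\[
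\frac1{2\delta}\int_{-\delta}^\delta\sup_{0\le t\le T}
\|{\mathcal U}_g(t)\Phi_g(0)-\Phi_g(t)\|\,dg\lesssim K^{-1/8}.
\]

Now use (\ref{close}) and the elementary inequality
$\Tr|\gamma_g/N-p|\le C\|q_1\Psi_g\|$. The left side of (\ref{main}) is at most
\[
C\Lambda^Cm^{-1/2}+Cm^{C'}K^{-1/8}.
\]
Choosing first $\beta$ and then $\alpha$ small enough makes this at most
$CN^{-\alpha}$. \hfill QED

The proof uses no information about the spectrum of three or more particles,
and for this reason it cannot decide whether a prescribed potential is
exceptional. We expect that, among nonresonant potentials, only those with a
three-body state at zero energy are exceptional, but this is not proved here.
The lifetime in Corollary 1 is also not optimal, since the recombination rate
suggests that the first molecule forms at a time of order $N$. Finally, the
repulsive core of $v$ may be arbitrarily high but must be finite, because the
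error terms in Lemma 2 have to be dominated by $u$.

\end{document}
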